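\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\renewcommand{\d}{\,\textnormal{d}}
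\allowdisplaybreaks

\title[Partial regularity for very soft potentials]{Partial regularity for the inhomogeneous Boltzmann equation with very soft potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove a partial regularity theorem for the space inhomogeneous Boltzmann equation without cutoff, valid for every very soft inverse power law. Limits of classical solutions with controlled mass, energy and entropy densities are locally bounded outside a closed set of positive codimension.
\end{abstract}
\maketitle

\section{Introduction}

This article concerns pointwise upper bounds for solutions $f\ge 0$ of the Boltzmann equation
\begin{equation}\label{e:boltzmann}
\partial_t f+v\cdot\nabla_x f=Q(f,f)=\int_{\R^3}\int_{S^2}(f'f'_*-ff_*)\,B\d\sigma\d v_*
\end{equation}
in $(0,T)\times\T^3\times\R^3$. As usual, $f_*$, $f'$ and $f'_*$ are the values of $f$ at $v_*$ and at
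\[ v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v'_*=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma. \]
We write $\theta$ for the angle between $v-v_*$ and $\sigma$, and consider non-cutoff kernels, symmetrized so that they vanish for $\theta>\pi/2$:
\begin{equation}\label{e:kernel}
B=|v-v_*|^\gamma\, b(\theta),\qquad c_b\,\theta^{-2-2s}\le b(\theta)\le C_b\,\theta^{-2-2s}\quad\text{for }0<\theta\le\pi/2 .
\end{equation}
A repulsive force proportional to the power $-p$ of the distance, with $p>2$, gives
\begin{equation}\label{e:powerlaw}
\gamma=\frac{p-5}{p-1},\qquad s=\frac1{p-1}.
\end{equation}

The regularity theory of \eqref{e:boltzmann} away from equilibrium asks whether a singularity can form while the macroscopic quantities stay under control, in the following sense.

\begin{assumption}\label{assumption}
There are positive constants $m_0,M_0,E_0,H_0$ such that, for every $(t,x)$,
\[ m_0\le\int_{\R^3}f\d v\le M_0,\qquad \int_{\R^3}f|v|^2\d v\le E_0,\qquad \int_{\R^3}f\log f\d v\le H_0. \]
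\end{assumption}

Under Assumption \ref{assumption}, the collision operator contains an integro-differential diffusion which is coercive in $H^s$ (see \cite{ADVW} and the general criterion of Chaker and Silvestre \cite{CS}). When $\gamma+2s\in[0,2]$, Imbert and Silvestre \cite{IS} turn this diffusion into $C^\infty$ estimates. This covers the forces with $p\ge3$. The remaining ones, $2<p<3$, are \emph{very soft}: $\gamma+2s<0$. For them the first step of the program, the $L^\infty$ bound of \cite{Sil}, needs an additional bound in $L^\infty_{t,x}L^m_v$ with $m>3/(3+\gamma+2s)$. Whether it can be dispensed with is one of the open problems in the survey \cite{ISsurvey}.

We show that the $L^\infty$ bound holds without any such hypothesis outside a small closed set. In order to allow for solutions that continue past a singularity, we also admit the kernels
\begin{equation}\label{e:regularized}
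B=\Phi(|v-v_*|)\,b(\theta),\qquad \Phi(\lambda)=(\lambda^2+\delta^2)^{\gamma/2},\qquad \delta\in[0,1].
\end{equation}

\begin{definition}\label{d:solution}
A classical solution is a smooth solution $f\ge0$ of \eqref{e:boltzmann}, with a kernel of the form \eqref{e:regularized}, which decays rapidly in $v$ together with its derivatives, locally uniformly in $t$. A limit solution is a weak limit in $L^1_{loc}$ of classical solutions $f_n$ with parameters $\delta_n\to0$, which satisfy Assumption \ref{assumption} with the same constants. Its singular set $\Sigma$ consists of the points of $(0,T)\times\T^3\times\R^3$ that have no neighborhood on which it is essentially bounded.
\end{definition}

\begin{remark}
The choice $\delta_n=0$ is allowed. Thus the results below include a priori estimates for smooth solutions with the kernel \eqref{e:kernel}. The set $\Sigma$ is relatively closed by definition.
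\end{remark}

Our main theorem is the following.

\begin{theorem}\label{thm:partial}
Let $s\in(1/2,1)$ and $-\frac{15s}{6-s}<\gamma<-2s$, so that $\varkappa_0:=15-\gamma+6\gamma/s$ is positive. Let $K\subset(0,T)\times\T^3\times\R^3$ be compact and $\varkappa<\varkappa_0$. There are $c,C,r_0>0$, depending on the solution only through the constants in Assumption \ref{assumption}, such that every limit solution satisfies
\begin{equation}\label{e:quantitative}
\big|\big\{P\in K\colon \|f\|_{L^\infty(B_{cr^{1-\gamma}}(P))}>2r^{-3}\big\}\big|\le Cr^{\varkappa}\qquad\text{for }0<r<r_0 .
\end{equation}
In particular, $\Sigma$ has Lebesgue measure zero and Hausdorff dimension at most $7-\varkappa_0/(1-\gamma)$. The theorem applies to every inverse power law \eqref{e:powerlaw} with $2<p<3$, and then
\[ \dim_H\Sigma\le 7-\tfrac12(p-2)(3p-5). \]
\end{theorem}

Here balls and dimensions are the Euclidean ones in $(t,x,v)$. As in the theorem of Caffarelli, Kohn and Nirenberg \cite{CKN}, the core of the proof is a criterion for boundedness in terms of the local dissipation. Given $r\in(0,1)$ and $P_0=(t_0,x_0,v_0)$, we set
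\[ \tau=r^{-\gamma},\qquad R=r^{\frac32+\frac\gamma{4s}}, \]
and, for $\rho\in[1,2]$,
\[ \cC_{r,\rho}(P_0)=\{-\rho\tau<t-t_0\le0,\ \ |x-x_0-(t-t_0)v_0|<\rho\tau R,\ \ |v-v_0|<\rho R\}. \]

\begin{theorem}\label{thm:criterion}
Let $s\in(1/2,1)$, $\gamma\in(-3,-2s)$, $R_0>0$ and $\beta>\beta_0:=-6-3\gamma-\frac{9\gamma}{2s}$. There is $r_0>0$, independent of $\delta$, with the following property. Let $f$ be a classical solution satisfying Assumption \ref{assumption}, and let $r<r_0$, $|v_0|\le R_0$ and $2\tau<t_0<T$. If
\begin{equation}\label{e:smallness}
\int_{\cC_{r,2}(P_0)}\int_{B_{2R}(v_0)}\frac{|\sqrt f(t,x,v)-\sqrt f(t,x,w)|^2}{|v-w|^{3+2s}}\d w\d v\d x\d t\le r^\beta,
\end{equation}
then $f\le 2r^{-3}$ in $\cC_{r,1}(P_0)$.
\end{theorem}

The $H$ theorem and coercivity bound the total integral of the density in \eqref{e:smallness} over bounded sets. The restriction on $\gamma$ in Theorem \ref{thm:partial} says that $r^{\beta_0}$ is much larger than the volume of the cylinder. Most cylinders then satisfy \eqref{e:smallness}.

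Let us describe the closest earlier work. Partial regularity for very soft potentials has been studied for solutions that do not depend on $x$. Golse, Gualdani, Imbert and Vasseur \cite{GGIV} bound the dimension of the set of singular times for the Landau equation, and Golse, Imbert, Ji and Vasseur \cite{GIJV} localize that analysis in $v$. Golse, Imbert and Silvestre \cite{GIS} bound the singular times for the Boltzmann equation. We take from these papers the idea of running De Giorgi's iteration on truncated entropies. In the homogeneous case, blow-up of smooth solutions has since been excluded for the physical kernels through the monotonicity of the Fisher information \cite{GS,ISV}. Free transport destroys that monotonicity. For inhomogeneous solutions with very soft potentials, the bounds and continuation criteria in \cite{Sil,HST} require more integrability than Assumption \ref{assumption} provides.

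The proof goes as follows. We rescale so that the mass density is unchanged. The interaction of $f$ with itself at the new unit scale is then of size one, whereas the coercivity constant becomes the small number $r^{-\gamma-2s}$. There is no upper bound for the diffusion kernel, since $f$ may concentrate at smaller scales. This causes two difficulties.

The first one is to localize the entropy in velocity. Collisions between nearby velocities can only be handled through the $H$ theorem, whose symmetry is broken by a cutoff function. We prove an algebraic inequality (Lemma \ref{l:algebra}) which, together with a weighted form of the cancellation lemma of \cite{ADVW}, shows that the error gains two powers of $|v-v_*|$. Particles that jump in from far away land on spheres, and the trace inequality controls them because $s>1/2$.

The second one is to gain integrability in $(t,x)$. We cut the excess $(f-k)_+$ into unit cells in velocity, and show that each piece conserves mass and momentum up to a controlled error. We then apply Serre's compensated integrability \cite{Serre18,Serre19} to each piece. Serre applied it in \cite{Serre18} to the mass-momentum tensor of the whole gas, and Serre and Silvestre \cite{SS} combined it with De Giorgi's iteration for scalar conservation laws. In our setting it controls the pieces that are spread out in velocity. The local coercivity estimate of \cite{CS} controls those that are concentrated.

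We do not prove that $\Sigma$ is empty, so the question in \cite{ISsurvey} is answered here only outside $\Sigma$. As in \cite{CKN}, a point is called regular when the solution is bounded near it. We do not claim smoothness there, since the coefficients depend on all the velocities at the same $(t,x)$. Nor do we claim that the bound on the dimension is optimal.

The article is organized as follows. Section \ref{s:prelim} contains the coercivity and cancellation estimates and the rescaling. In Section \ref{s:entropy} we prove the local entropy inequality, and in Section \ref{s:gain} the gain of integrability. Both theorems are proved in Section \ref{s:theorems}.

\section{Preliminaries}\label{s:prelim}

\subsection{Notation}
From now on $s\in(1/2,1)$ and $a:=-\gamma\in(2s,3)$. Constants $c,C,N$ may depend on $s$, $\gamma$, $c_b$, $C_b$, $R_0$ and the constants in Assumption \ref{assumption}, but never on $\delta$ or $r$. We write
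\[ \cT=\partial_t+v\cdot\nabla_x,\quad z=v-v_*,\quad \bar v=\tfrac12(v+v_*),\quad \Delta\psi=\psi'+\psi'_*-\psi-\psi_*, \]
and $\textnormal{d}\Omega=\textnormal{d}\sigma\d v_*\d v$. For a ball $\cB$, we let $2\cB$ be its concentric double and
\[ [u]_{\cB}^2=\int_\cB\int_\cB\frac{|u(v)-u(w)|^2}{|v-w|^{3+2s}}\d w\d v. \]

The points $v,v',v_*,v'_*$ are the vertices of a rectangle with center $\bar v$, diagonal $|z|$ and short side $|v'-v|=|z|\sin(\theta/2)$. A \emph{weight} is a function $\zeta=\zeta(\bar v,|z|,\theta)$. The measure $B\zeta\d\Omega$ is invariant under the exchange of starred with unstarred variables, and of primed with unprimed ones. Hence
\begin{align}
\int Q(f,f)\psi\d v&=\int Bff_*(\psi'-\psi)\d\Omega,\label{e:weak}\\
\int B\zeta\, hh_*(\psi'-\psi)\d\Omega&=-\frac14\int B\zeta\,(h'h'_*-hh_*)\Delta\psi\d\Omega.\label{e:symmetric}
\end{align}
Computations with collision integrals are first carried out with $b\one_{\theta>\theta_0}$ in place of $b$. All upper bounds are uniform in $\theta_0$, and we let $\theta_0\to0$ without further comment. In this limit, $Q(f,f)$ converges locally uniformly because $f$ is smooth, and the dissipation terms converge monotonically. The lower bound on $b$ is used only after the limit.

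\subsection{Coercivity and cancellation}
We use the following result \cite[Theorem 1.3]{CS}. Let $K\ge0$ be a kernel such that
\begin{equation}\label{e:density}
|\{w\in\cB\colon K(v,w)\ge\lambda|v-w|^{-3-2s}\}|\ge\mu|\cB|\qquad\text{for every ball $\cB$ and every $v\in\cB$.}
\end{equation}
Then $\iint_{2\cB\times2\cB}|u(v)-u(w)|^2K(v,w)\d w\d v\ge c(\mu)\lambda[u]^2_\cB$ for every ball $\cB$. It is stated there for the unit ball, and the general case follows by translation and dilation. We need the consequence that distant collision partners alone give coercivity on arbitrarily small balls.

\begin{lemma}\label{l:coercive}
There is $r_1\in(0,1)$ such that the following holds. If $f=f(v)$ satisfies Assumption \ref{assumption} and $\cB\subset B_{R_0+1}$ is a ball of radius at most $r_1/4$, then for every $u$,
\[ \int Bf_*(u'-u)^2\,\one_{|z|\ge r_1}\one_{v,v'\in2\cB}\d\Omega\ge c[u]_\cB^2 . \]
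\end{lemma}

\begin{proof}
We recall the construction of the cone of nondegeneracy from \cite{Sil}. By Assumption \ref{assumption}, there are $A_1$ and $R_1$ with $\int_{B_{R_1}}\min(f,A_1)\ge m_0/2$. Choose $r_1$ so that $A_1|B_{r_1}|\le m_0/4$, and let $R_2=R_0+R_1+2$. For $v'\in2\cB$ and $e\in S^2$, consider the planar integral
\[ I(v',e)=\int_{\{y\perp e,\ r_1\le|y|\le R_2\}}\min(f,A_1)(v'+y)\d y. \]
It is bounded by $C$, and
\[ \int_{S^2}I(v',e)\d e=2\pi\int_{r_1\le|y|\le R_2}\frac{\min(f,A_1)(v'+y)}{|y|}\d y\ge c. \]
Thus $I(v',\cdot)\ge c$ on a symmetric set of directions of measure at least $c$.

The double cone with vertex $v'$ and these directions fills a fixed fraction of every ball containing $v'$. Indeed, let $e_0$ be a unit vector pointing from $v'$ to the center of the ball. If $|e\cdot e_0|\ge c'$, then one of the two rays from $v'$ in the directions $\pm e$ stays in the ball for $c'$ times its radius. The other directions have measure $4\pi c'$, which we take small.

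In Carleman's coordinates (see \cite{Sil}), the integral in the statement equals
\[ \iint_{2\cB\times2\cB}(u'-u)^2\,\frac4{|v-v'|}\int_{y\perp v-v'}f(v'+y)\frac{B\one_{|z|\ge r_1}}{|z|}\d y\d v\d v', \]
where $|z|^2=|v-v'|^2+|y|^2$ and $\tan(\theta/2)=|v-v'|/|y|$. Since $|v-v'|\le r_1$, its kernel is at least $c|v-v'|^{-3-2s}$ when $v$ lies in the cone at $v'$. We apply the result of \cite{CS} to the kernel which equals $c|v-v'|^{-3-2s}$ on these cones and vanishes off them, taking all directions when $v'\notin2\cB$.
\end{proof}

The next lemma is the cancellation lemma of \cite{ADVW}, with a weight that may depend on the center of mass. Given a weight $\zeta(\bar v,\lambda,\theta)$, we let
\[ \|\zeta\|(v,v_*)=\sup\big(|\zeta|+\lambda|\partial_\lambda\zeta|+\lambda^2|\nabla_w^2\zeta|\big)(w,\lambda,\theta), \]
where the supremum is over all $\theta$, all $\lambda\in[|z|,2|z|]$ and all $w$ with $|w-\bar v|\le|z|$.

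\begin{lemma}\label{l:cancel}
For every weight $\zeta$ and all functions $\varphi,\psi$ of the velocity,
\[ \Big|\int B\zeta\,\varphi_*(\psi'-\psi)\d\Omega\Big|\le C\iint\Phi(|z|)\,\|\zeta\|\,|\varphi_*|\,|\psi|\d v_*\d v. \]
\end{lemma}

\begin{proof}
In the term with $\psi'$, we change variables from $v$ to $v'$ for fixed $v_*$ and $\sigma$. The Jacobian is $\frac14\cos^2\frac\theta2$. With $y=v'-v_*$, we have $|y|=|z|\cos\frac\theta2$ and $\sigma=\cos\frac\theta2\,\frac y{|y|}+\sin\frac\theta2\,e$ for a unit vector $e\perp y$. Moreover,
\[ \textnormal{d}\sigma=\frac{\sin\theta}{4\cos\frac\theta2}\d\theta\d e,\qquad \bar v=\frac{v'+v_*}2-\frac{|y|}2\tan\tfrac\theta2\;e. \]
After renaming $v'$ as $v$, the integral in the statement becomes $\iint\varphi_*\psi\,W\d v_*\d v$, where
\[ W=\int_0^{\pi/2}\!b\sin\theta\int_{e\perp z}\Big(\frac{\Phi(\lambda_\theta)}{\cos^3\frac\theta2}\,\zeta\big(\bar v-\tfrac{|z|}2\tan\tfrac\theta2\,e,\lambda_\theta,\theta\big)-\Phi(|z|)\zeta(\bar v,|z|,\theta)\Big)\d e\d\theta \]
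and $\lambda_\theta=|z|/\cos\frac\theta2$. The term of first order in $e$ integrates to zero. The function $\Phi$ is decreasing and $\lambda|\Phi'|\le a\Phi$, so the inner integral is at most $C\theta^2\Phi(|z|)\|\zeta\|$ in absolute value. Finally, $\int b\,\theta^2\sin\theta\d\theta<\infty$.
\end{proof}

These two lemmas give the entropy dissipation estimate of \cite{ADVW} (see also \cite{CS2}), uniformly in $\delta$.

\begin{corollary}\label{c:global}
Every classical solution satisfying Assumption \ref{assumption} obeys
\[ \int_0^T\int_{\T^3}[\sqrt f]^2_{B_{R_0}}\d x\d t\le C(1+T). \]
\end{corollary}

\begin{proof}
The total entropy is bounded above and below by Assumption \ref{assumption}. By the $H$ theorem, $D=\frac14\int B(f'f'_*-ff_*)\Delta\log f\d\Omega$ has a bounded integral in $(t,x)$. Its integrand is nonnegative, so $D$ only decreases if we replace $\delta$ by $1$. For that kernel,
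\[ D\ge\int Bf_*f\log\frac f{f'}\d\Omega\ge\int Bf_*(\sqrt{f'}-\sqrt f)^2\d\Omega-\int Bf_*(f'-f)\d\Omega. \]
The last integral is at most $CM_0^2$ by Lemma \ref{l:cancel}. By Lemma \ref{l:coercive} and a finite covering, the other one controls the part of $[\sqrt f]^2_{B_{R_0}}$ with $|v-w|\le r_1/8$. The remaining part is at most $CM_0$.
\end{proof}

\subsection{Rescaling}\label{ss:rescaling}
Let $f$, $P_0$ and $r$ be as in Theorem \ref{thm:criterion}, with $r$ small. Until the end of the proof of that theorem, we replace $f$ by
\[ r^3f(t_0+\tau t,\ x_0+\tau tv_0+\tau rx,\ v_0+rv). \]
This function solves \eqref{e:boltzmann} with $\delta/r$ in place of $\delta$. We still have $\int f\d v\le M_0$ and $\Phi(\lambda)\le\lambda^{-a}$, and Lemma \ref{l:cancel} still holds. We set
\[ \kappa=r^{a-2s},\qquad L=R/r=\kappa^{-\frac1{4s}}. \]
The cylinder $\cC_{r,\rho}(P_0)$ becomes $D_\rho\times B_{\rho L}$, where $D_\rho=(-\rho,0]\times B_{\rho L}$. Since $R\to0$ as $r\to0$, Lemma \ref{l:coercive} gives
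\begin{equation}\label{e:coercive}
\int Bf_*(u'-u)^2\,\one_{|z|\ge2}\one_{v,v'\in2\cB}\d\Omega\ge c\kappa[u]_\cB^2\qquad\text{for every ball }\cB\subset B_{3L}.
\end{equation}

We fix the exponents
\[ \vartheta=\frac1{2s}\in(0,1),\qquad \alpha=\frac{2s}{3+2s},\qquad q=1+\frac\alpha3. \]
For $\rho\in[1,2]$, let $k_\rho=3-\rho$ and $u_\rho=(\sqrt f-\sqrt{k_\rho})_+$. The iteration will be run on the quantities
\[ \cE(\rho)=\kappa\int_{D_\rho}[u_\rho]^2_{B_{\rho L}}\d x\d t,\qquad Y(\rho)=\int_{D_\rho}\int_{B_{\rho L}}f^q\one_{f>k_\rho}\d v\d x\d t. \]
Both are finite and nondecreasing in $\rho$. After the change of variables, \eqref{e:smallness} implies
\begin{equation}\label{e:smallness2}
\cE(2)\le r^{\beta-3-3a}=\kappa^{\frac9{2s}}\,r^{\beta-\beta_0}.
\end{equation}

\section{Localizing the entropy}\label{s:entropy}

In this section and the next, we fix $1\le\rho_1<\rho_2\le2$ and let $\eps=\rho_2-\rho_1$. We write $X\lesssim X'$ when $X\le C(|\log r|/\eps)^NX'$. Our aim is to bound the dissipation in the smaller cylinder by
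\[ U:=Y(\rho_2)+\cE(\rho_2)^\vartheta\,Y(\rho_2)^{1-\vartheta}. \]
We first sort the collisions into three classes and estimate the error terms. We then prove the entropy inequality.

\subsection{Splitting the collisions}
Let
\[ k=\tfrac12(k_{\rho_1}+k_{\rho_2}),\qquad E=\{f>k\},\qquad h=(f-k)_+,\qquad g=\min(f,k). \]
Let $\eta(t,x,v)\in[0,1]$ be smooth and equal to $1$ on $D_{\rho_1}\times B_{\rho_1L}$. For $t\le0$, let it vanish outside the corresponding cylinder with parameter $\rho_1+\eps/2$. Since $|v|\le2L$ on its support, we can arrange that
\[ |\cT\eta|\le C/\eps,\qquad|\nabla_v\eta|\le1/d,\qquad|\nabla^2_v\eta|\le1/d^2,\qquad\text{where }d=\eps L/C_* \]
and $C_*\ge40$ is an absolute constant. We set $\phi=\eta^2$. The ball $B^\sharp=B_{(\rho_1+3\eps/4)L}$ contains all velocities within distance $10d$ of the support of $\eta$. Note that $1/d\le C/\eps$.

Most of the estimates are for fixed $(t,x)\in D_{\rho_2}$, and we omit these variables. Let $\chi$ be smooth with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $\nu\in(0,1/64]$ be an absolute constant, chosen in the proof of Proposition \ref{p:entropy}. We define the weights
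\[ \zeta_0=\chi(|z|)\Big(1-\chi\Big(\frac{\nu d\,\eta(\bar v)}{|z|}\Big)\Big),\qquad \zeta_2=1-\chi\Big(\frac{|v'-v|}d\Big),\qquad\zeta_1=1-\zeta_0-\zeta_2 . \]
They take values in $[0,1]$, they satisfy $\|\zeta_j\|\le C$, and
\begin{align}
\zeta_0\ne0&\quad\Longrightarrow\quad|z|\le2\ \text{ and }\ |z|\le\nu d\,\eta(\bar v),\label{e:zeta0}\\
\zeta_1\ne0\text{ and }|z|\le1&\quad\Longrightarrow\quad\eta(\bar v)\le C|z|/d.\label{e:zeta1}
\end{align}
Thus $\zeta_0$ selects collisions between nearby velocities on which $\phi$ is almost constant, and $\zeta_2$ selects long jumps. We write
\begin{equation}\label{e:split}
Bf_*=A+B\zeta_0h_*+B\zeta_2f_*,\qquad A:=B(\zeta_1f_*+\zeta_0g_*).
\end{equation}
The kernel $A$ will be treated as that of a linear operator.

All errors are measured by
\[ \cR=\int_{B_{\rho_2L}}f^q\one_{f>k_{\rho_2}}\d v+\big(\kappa[u_{\rho_2}]^2_{B_{\rho_2L}}\big)^\vartheta\,\|u_{\rho_2}\|_{L^2(B_{\rho_2L})}^{2-2\vartheta}. \]
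By H\"older's inequality,
\begin{equation}\label{e:RU}
\int_{D_{\rho_2}}\cR\d x\d t\le U.
\end{equation}
We abbreviate
\[ G=f\log^2(e+f)\one_{E\cap B^\sharp},\qquad\Theta=\phi\log(e+f)\one_E. \]
A family of functions $\psi_i(v)$ is called \emph{admissible} if $\sum_i\|\psi_i\|_{C^2(B_2(v))}\le C$ for every $v$. The single function $1$ is such a family.

\begin{lemma}\label{l:errors}
Let $(\psi_i)$ be admissible and $\Xi_i=\phi\psi_i$. Each of the following quantities is $\lesssim\cR$:
\begin{enumerate}
\item[(i)] $\displaystyle\int G\d v$\quad and\quad $\displaystyle d^{-2}\iint_{|z|\le2}|z|^{2-a}(1+f_*)\,G\d v_*\d v$,
\item[(ii)] $\displaystyle\iint|z|^{-a}f_*\Theta\d v_*\d v$,
\item[(iii)] $\displaystyle\int B\zeta_2ff_*(\Theta+\Theta')\d\Omega$,
\item[(iv)] $\displaystyle\sum_i\int G\,\Big|\iint A\,(\Xi_i'-\Xi_i)\d\sigma\d v_*\Big|\d v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $u=u_{\rho_2}$ and $\cB=B_{\rho_2L}$. We have $|\{u>0\}|\le M_0$. Since $L$ is large, every $v\in\cB$ is within distance $C$ of a subset of $\cB$ of measure one on which $u=0$. Hence $\|u\|_{L^2(\cB)}\le C[u]_\cB$. Let $\tilde u$ be the product of $u$ and a standard cutoff, equal to $1$ on $B^\sharp$ and supported in $B_{(\rho_1+7\eps/8)L}$. Since $k-k_{\rho_2}=\eps/2$,
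\begin{equation}\label{e:utilde}
f\one_{E\cap B^\sharp}\lesssim\tilde u^2,\qquad\|\tilde u\|_{H^s(\R^3)}\lesssim[u]_\cB .
\end{equation}
For every sphere $S$,
\[ \|\tilde u\|_{L^3}^2+\|\tilde u\|_{L^2(S)}^2\le C\|\tilde u\|_{H^s}^{2\vartheta}\|\tilde u\|_{L^2}^{2-2\vartheta}. \]
The first term is bounded by the Sobolev and H\"older inequalities. For the second, the area of $S$ inside any ball of radius $\lambda$ is at most $C\lambda^2$. The Littlewood--Paley pieces therefore satisfy
\[ \|\tilde u_j\|_{L^2(S)}\le C2^{j/2}\min\big(\|\tilde u\|_{L^2},2^{-js}\|\tilde u\|_{H^s}\big), \]
and we can sum over $j$ because $s>1/2$. As $d^{-2}\lesssim L^{-2}=\kappa^\vartheta$, we obtain
\begin{equation}\label{e:trace}
d^{-2}\Big(\|\tilde u\|_{L^3}^2+\sup_S\|\tilde u\|^2_{L^2(S)}\Big)\lesssim\cR .
\end{equation}
We also note that the mass bound controls $\log(e+f)$ in $L^m(B_2(v_*))$, uniformly in $v_*$, for every $m<\infty$.

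(i) The first bound holds because $G\le Cf^q\one_{E\cap B^\sharp}$. It also covers the part of the second integral without $f_*$. Since $a<3$, the function $|z|^{2-a}\log^2(e+f)$ of $v$ is bounded in $L^3(B_2(v_*))$. Hence $\int_{|z|\le2}|z|^{2-a}G\d v\lesssim\|\tilde u\|_{L^3}^2$ for every $v_*$. We integrate against $f_*$ and use \eqref{e:trace}.

(ii) The region $|z|\ge\min(1,d)$ contributes $\lesssim\int\Theta\le\int G$. In the remaining region, $v_*\in B^\sharp$ and $f_*\le2+h_*$. We conclude because $\int_{|z|\le1}|z|^{-a}\log(e+f)\d v\le C$.

(iii) If $\zeta_2\ne0$, then $|z|\ge d$ and $\theta\ge d/|z|$. Therefore
\[ \int B\zeta_2\d\sigma\le C|z|^{2s-a}d^{-2s}\one_{|z|\ge d}\le Cd^{-a}, \]
and the term with $\Theta$ is $\lesssim\int G$. For the other term, $v'$ runs over a sphere $S$ of diameter $|z|$, and $B\zeta_2\le C|z|^{-a}(|z|/d)^{2+2s}$. Thus
\[ \int B\zeta_2\Theta'\d\sigma\le Cd^{-2-a}\int_S\Theta\lesssim d^{-2}\|\tilde u\|^2_{L^2(S)}. \]
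We integrate against $ff_*$ and use \eqref{e:trace}.

(iv) Let $\zeta$ be $\zeta_0$ or $\zeta_1$, and $I=\sum_i|\int B\zeta(\Xi_i'-\Xi_i)\d\sigma|$. For fixed $v$, $v_*$ and $\theta$, the weight is constant and the mean of $v'-v$ is $-z\sin^2\frac\theta2$. If $|z|\ge1$, we use Taylor's formula where $|v'-v|\le1$ and the bound $\sum_i|\Xi_i|\le C$ elsewhere. This gives $I\lesssim|z|^{2s-a}\le1$. If $|z|\le1$, Taylor's formula gives
\[ I\le C\sum_i\Big(|z|^{1-a}|\nabla\Xi_i(v)|+|z|^{2-a}\sup_{B_{|z|}(v)}|\nabla^2\Xi_i|\Big). \]
For $\zeta=\zeta_0$ this is $\lesssim|z|^{1-a}$, which is integrable against $g_*\le2$. For $\zeta=\zeta_1$, we have $\eta\le C|z|/d$ on $B_{|z|}(v)$ by \eqref{e:zeta1}, so that $I\le Cd^{-2}|z|^{2-a}$. The claim now follows from (i).
\end{proof}

\subsection{The entropy inequality}
Let $\omega=c_1\kappa$, where $c_1\in(0,1)$ is a small constant chosen below. We set
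\[ F=h+\omega,\qquad\ell=\log(F/\omega),\qquad\cH=F\ell-h. \]
Then $\cH$ is a $C^1$ function of $f$ with derivative $\ell$. Since $|\log\omega|\le C|\log r|$,
\begin{equation}\label{e:logs}
\phi\ell\lesssim\Theta,\qquad\text{and}\qquad 0\le\cH,\ F\one_E,\ F\ell^2\lesssim G\quad\text{in }B^\sharp .
\end{equation}
The collisions of $h$ with itself are described by
\[ J=h'h'_*-hh_*,\qquad S=\Delta\ell,\qquad\Pi=\max(FF_*,F'F'_*),\qquad\cJ=|JS|+\frac{J^2}\Pi. \]
We write $\bar\eta=\eta(\bar v)$ and $\bar\phi=\phi(\bar v)$. The purpose of this subsection is to prove the next proposition.

\begin{proposition}\label{p:entropy}
We have
\[ \cE(\rho_1)+\int_{D_{\rho_2}}\int B\zeta_0\,\bar\phi\,\cJ\d\Omega\d x\d t\lesssim U. \]
\end{proposition}

The dissipation $\cJ$ only sees the sum $S$ of the increments $X=\ell'-\ell$ and $X_*=\ell_*'-\ell_*$, while the cutoff produces errors involving each of them. The following lemma controls what is missing by
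\[ \cN=-(h'-h)(h'_*-h_*), \]
whose integral is governed by the cancellation lemma. The price for the shift by $\omega$ is
\[ H=\omega\big(\sqrt{F'}-\sqrt F\big)^2+\omega\big(\sqrt{F'_*}-\sqrt{F_*}\big)^2 . \]

\begin{lemma}\label{l:algebra}
For all numbers $h,h_*,h',h'_*\ge0$ and $\omega>0$, with an absolute constant $C$,
\begin{gather}
\cJ\le3JS+CH,\label{e:alg1}\\
\cN_-\le C(\cJ+H),\label{e:alg2}\\
|J|\,(|X|+|X_*|)\le4\cJ+3\sqrt{\cJ\cN_+}.\label{e:alg3}
\end{gather}
\end{lemma}

\begin{proof}
The statements are invariant under both exchanges of variables, so we assume $S\ge0$ and $X\ge X_*$. Then $\Pi=F'F'_*$, and
\[ J_F:=F'F'_*-FF_*=\Pi(1-e^{-S})\in[0,\Pi S]. \]
We have $J=J_F-j$ with $j=\omega\Delta h$. Since $\Pi\ge\omega\max(F,F',F_*,F'_*)$,
\begin{equation}\label{e:j}
j^2/\Pi\le CH.
\end{equation}

If $|j|\le J_F/2$, then $0\le J\le\frac32\Pi S$ and $\cJ\le3JS$. Otherwise $J^2/\Pi\le9j^2/\Pi$, and \eqref{e:alg1} follows once we show that $(JS)_-\le2j^2/\Pi$. Suppose then that $J<0$. In this case $|J|\le FF_*$ and $j=J_F+|J|$, while $S\le J_F/(FF_*)$. If $\Pi\le2FF_*$, we get $|J|S\le2j^2/\Pi$. If $\Pi>2FF_*$, then $J_F\ge\Pi/2$ and $|J|S\le J_F\le2j^2/\Pi$. This proves \eqref{e:alg1}.

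Next, we observe that
\[ \cN=-\Pi\,(1-e^{-X})(1-e^{-X_*}). \]
If $\cN<0$, then $X,X_*\in(0,S)$, and so $\cN_-\le J_F^2/\Pi\le2(J^2+j^2)/\Pi$. With \eqref{e:j}, this gives \eqref{e:alg2}.

The inequality \eqref{e:alg3} is clear if $|X|+|X_*|\le4S$. Otherwise $X_*<0$ and $|X_*|\le X\le\frac53|X_*|$. Hence
\[ \cN\ge\Pi\,(1-e^{-|X_*|})(e^{|X_*|}-1)\ge\Pi X_*^2\ge\tfrac19\Pi\,(|X|+|X_*|)^2, \]
and \eqref{e:alg3} follows from $|J|\le\sqrt{\cJ\Pi}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:entropy}]
We test the equation with $\phi\ell$. We have $f\le h+k$, with equality where $\ell>0$. By \eqref{e:weak} and \eqref{e:split},
\[ \int Q(f,f)\phi\ell\d v\le I_1+I_2+I_3+I_4, \]
where
\begin{align*}
I_1&=\int B\zeta_2ff_*\phi'\ell'\d\Omega,&I_2&=k\int B(1-\zeta_2)f_*(\phi'\ell'-\phi\ell)\d\Omega,\\
I_3&=\int A\,h\,(\phi'\ell'-\phi\ell)\d\Omega,&I_4&=\int B\zeta_0hh_*(\phi'\ell'-\phi\ell)\d\Omega.
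\end{align*}
Lemma \ref{l:errors} (iii) gives $I_1\lesssim\cR$. Lemmas \ref{l:cancel} and \ref{l:errors} (ii) give $|I_2|\lesssim\cR$. Below, $O(\cR)$ denotes any term whose absolute value is $\lesssim\cR$.

\smallskip
\textbf{Step 1: the linear part.}
Let $\tilde h=h-\omega\ell\in[0,h]$. From $F\log(F'/F)\le F'-F-(\sqrt{F'}-\sqrt F)^2$ we obtain
\[ h(\phi'\ell'-\phi\ell)\le\cH\,(\phi'-\phi)+\big((\phi\tilde h)'-\phi\tilde h\big)-\phi'(\sqrt{F'}-\sqrt F)^2. \]
We integrate against $A$. The first term contributes only for $v\in B^\sharp$, and gives $O(\cR)$ by \eqref{e:logs} and Lemma \ref{l:errors} (iv).

We apply Lemma \ref{l:cancel} to the second term. The part $B\zeta_0g_*$ of $A$ gives at most $C\int\phi h\d v$. So does the part $B\zeta_1f_*$ in the region $|z|\ge1/2$. If $|z|<1/2$ and $\|\zeta_1\|(v,v_*)\ne0$, then $\phi(v)\le C|z|^2/d^2$ by \eqref{e:zeta1}, and we use Lemma \ref{l:errors} (i). Thus
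\[ I_3\le-\int A\phi'(\sqrt{F'}-\sqrt F)^2\d\Omega+O(\cR). \]

Note that $A=Bf_*$ when $|z|\ge2$ and $|v'-v|\le d$. For $w$ with $\eta(w)>0$, let $\cB_w$ be the ball with center $w$ and radius $d\eta(w)/8$. On $2\cB_w$ we have $|\eta-\eta(w)|\le\eta(w)/4$. We apply \eqref{e:coercive} to $\sqrt F$ on $\cB_w$ and integrate with respect to $\phi(w)|\cB_w|^{-1}\d w$. For this measure, the set $\{w\colon v'\in2\cB_w\}$ has mass at most $C\phi'$. If $|v-v'|\le d\eta(v)/32$, then $v,v'\in\cB_w$ whenever $|w-v|\le d\eta(v)/32$, and these $w$ have mass at least $c\phi(v)$. Therefore
\begin{equation}\label{e:I3}
I_3\le-c\kappa\cG+O(\cR),\qquad\cG:=\iint_{|v-v'|\le d\eta(v)/32}\phi\,\frac{(\sqrt{F'}-\sqrt F)^2}{|v-v'|^{3+2s}}\d v'\d v .
\end{equation}

\smallskip
\textbf{Step 2: the quadratic part.}
By \eqref{e:symmetric}, $I_4=-\frac14\int B\zeta_0J\Delta(\phi\ell)\d\Omega$. On the support of $\zeta_0$, we have $\xi:=|z|/(d\bar\eta)\le\nu$, and $|\nabla\phi|\le C\bar\eta/d$ on the collision rectangle. We write
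\[ \Delta(\phi\ell)=\bar\phi S+(\phi'-\bar\phi)X+(\phi'_*-\bar\phi)X_*+(\phi'-\phi)\ell+(\phi_*'-\phi_*)\ell_* . \]
With $\Lambda=\log(\Pi/\omega^2)\ge\ell+\ell_*$, this gives
\[ -J\Delta(\phi\ell)\le\bar\phi\,\Big(-JS+C\xi|J|(|X|+|X_*|)+C\xi\theta|J|\Lambda\Big). \]
By \eqref{e:alg1}, \eqref{e:alg3} and Young's inequality, the bracket is at most
\[ -\tfrac14\cJ+C\xi\cJ+CH+C_1\xi^2\cN_++C\xi^2\theta^2\Pi\Lambda^2, \]
where the constants are absolute. By \eqref{e:alg2}, $\cN_+\le\cN+C(\cJ+H)$. We now fix $\nu$ small. Since $\bar\phi\xi^2=|z|^2/d^2$, we arrive at
\begin{equation}\label{e:pointwise}
-J\Delta(\phi\ell)\le-\tfrac18\bar\phi\cJ+C\bar\phi H+d^{-2}|z|^2\big(C_1\cN+C\theta^2\Pi\Lambda^2\big).
\end{equation}

We integrate the last three terms against $B\zeta_0$. By symmetry, and by Lemma \ref{l:cancel} with the weight $|z|^2\zeta_0$,
\[ \int B\zeta_0|z|^2\cN\d\Omega=2\int B\zeta_0|z|^2h_*(h'-h)\d\Omega\le C\iint_{|z|\le2}|z|^{2-a}f_*G\d v_*\d v. \]
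Next, $\Pi\Lambda^2$ equals either $FF_*(\ell+\ell_*)^2$ or the same expression with primes. By symmetry and \eqref{e:logs},
\[ \int B\zeta_0|z|^2\theta^2\Pi\Lambda^2\d\Omega\lesssim\iint_{|z|\le2}|z|^{2-a}(1+f_*)G\d v_*\d v. \]
After multiplication by $d^{-2}$, both right-hand sides are $\lesssim\cR$ by Lemma \ref{l:errors} (i).

For the term with $H$, fix $v$ and consider the image of the measure $B\one_{|z|\le2}\d\sigma\d v_*$ under the map to $y=v'-v$. It is invariant under rotations. Since $|y|=|z|\sin\frac\theta2$, its density is at most
\[ C|y|^{-3-2s}\int_0^2\lambda^{2-a+2s}\d\lambda . \]
On the support of $\zeta_0$, we have $\bar\phi\le C\phi$ and $|v'-v|\le d\eta(v)/32$. Hence $\int B\zeta_0\bar\phi H\d\Omega\le C\omega\cG$. The quantity $\cG$ is finite, because $\sqrt F$ is Lipschitz. We choose $c_1$ so small that this term is absorbed by \eqref{e:I3}.

\smallskip
\textbf{Step 3: conclusion.}
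We have shown that
\[ c\kappa\cG+c\int B\zeta_0\bar\phi\cJ\d\Omega\le-\int Q(f,f)\phi\ell\d v+O(\cR). \]
Now $\ell\,Q(f,f)=\cT\cH$. We integrate over $D_{\rho_2}$, and the boundary term at $t=0$ has a favorable sign. Since $\int\cH|\cT\phi|\d v\lesssim\cR$, the integral of the left-hand side is $\lesssim U$ by \eqref{e:RU}.

Finally, $u_{\rho_1}=(\sqrt{F+k-\omega}-\sqrt{k_{\rho_1}})_+$ is a $1$-Lipschitz function of $\sqrt F$, and $\eta=1$ on $D_{\rho_1}\times B_{\rho_1L}$. For $(t,x)\in D_{\rho_1}$ this gives
\[ [u_{\rho_1}]^2_{B_{\rho_1L}}\le\cG+Cd^{-2s}\int G\d v, \]
and hence $\cE(\rho_1)\lesssim U$.
\end{proof}

\section{Gaining integrability}\label{s:gain}

We keep the notation of Section \ref{s:entropy}. The goal of this section is the following superlinear estimate.

\begin{proposition}\label{p:gain}
We have
\[ Y(\rho_1)\lesssim U^{4\alpha/3}\,\big(\cE(\rho_2)/\kappa\big)^{1-\alpha}. \]
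\end{proposition}

In the first subsection we bound the sources in the balance laws for the pieces of $\phi h$. In the second we apply compensated integrability.

\subsection{Approximate conservation laws}

\begin{lemma}\label{l:balance}
For every admissible family $(\psi_i)$,
\[ \sum_i\int_{D_{\rho_2}}\Big|\int\psi_i\,\cT(\phi h)\d v\Big|\d x\d t\lesssim U. \]
\end{lemma}

\begin{proof}
Almost everywhere, $\cT(\phi h)=h\cT\phi+\phi\one_EQ(f,f)$, and $\int h|\cT\phi|\d v\lesssim\cR$. Let $\Xi_i=\phi\psi_i$. Since $f=k+h-(k-f)_+$, we have the identity
\[ f\big((\Xi_i\one_E)'-\Xi_i\one_E\big)=k\big((\Xi_i\one_E)'-\Xi_i\one_E\big)+h(\Xi_i'-\Xi_i)-n\,\Xi_i', \]
where $n=h(1-\one_E')+(k-f)_+\one_E'\ge0$. We insert it in \eqref{e:weak}, except for the long jumps, and find
\begin{align*}
\int Q(f,f)\Xi_i\one_E\d v={}&\int B\zeta_2ff_*\big((\Xi_i\one_E)'-\Xi_i\one_E\big)\d\Omega\\
&+k\int B(1-\zeta_2)f_*\big((\Xi_i\one_E)'-\Xi_i\one_E\big)\d\Omega+\int Ah(\Xi_i'-\Xi_i)\d\Omega\\
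&-\frac14\int B\zeta_0J\Delta\Xi_i\d\Omega-\int B(1-\zeta_2)f_*\,n\,\Xi_i'\d\Omega.
\end{align*}
We take absolute values of these five integrals and sum over $i$. Note that $\sum_i|\Xi_i|\one_E\le C\Theta$. The first three sums are $\lesssim\cR$. This follows from Lemma \ref{l:errors} (iii), from Lemmas \ref{l:cancel} and \ref{l:errors} (ii), and from Lemma \ref{l:errors} (iv), respectively.

In the fourth integral, $\Delta\Xi_i$ is a mixed second difference on a rectangle of area at most $\theta|z|^2$. On the support of $\zeta_0$, where $|z|\le d\bar\eta$, it follows that
\[ \sum_i|\Delta\Xi_i|\le C\theta|z|^2(\bar\eta^2+d^{-2})\le C\theta\bar\eta\,\big(|z|^2+|z|/d\big). \]
Hence
\[ |J|\sum_i|\Delta\Xi_i|\le\bar\phi\cJ+C\theta^2\big(|z|^4+d^{-2}|z|^2\big)\Pi\one_{J\ne0}. \]
If $J\neq0$, then $\Pi>\omega^2$. So $\Pi\one_{J\ne0}$ is bounded by $FF_*(\one_E+(\one_E)_*)$ plus the same expression with primes. We use symmetry, \eqref{e:logs}, Lemma \ref{l:errors} (i), and the bound $|z|^{4-a}\le C$ for $|z|\le2$. The fourth sum is then
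\[ \lesssim\tilde\cR:=\cR+\int B\zeta_0\bar\phi\cJ\d\Omega. \]
By \eqref{e:RU} and Proposition \ref{p:entropy}, the integral of $\tilde\cR$ over $D_{\rho_2}$ is $\lesssim U$.

The fifth sum is at most $C\mathfrak n$, where $\mathfrak n=\int B(1-\zeta_2)f_*n\phi'\d\Omega\ge0$. The estimates above, applied to the single function $\psi=1$, show that
\[ \Big|\mathfrak n+\int\cT(\phi h)\d v\Big|\lesssim\tilde\cR. \]
The integral of $\int\cT(\phi h)\d v$ over $D_{\rho_2}$ is the mass of $\phi h$ at $t=0$, which is nonnegative. Therefore $\int_{D_{\rho_2}}\mathfrak n\d x\d t\lesssim U$.
\end{proof}

\subsection{Compensated integrability}
We use Serre's inequality \cite{Serre18,Serre19} in dimension four. Let $\mathbb A$ be an integrable, compactly supported field of positive semidefinite symmetric $4\times4$ matrices on $\R^4$, whose row-wise divergence is a finite measure. Then
\begin{equation}\label{e:serre}
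\int_{\R^4}(\det\mathbb A)^{1/3}\le C\,\|\operatorname{Div}\mathbb A\|_{\mathcal M(\R^4)}^{4/3}.
\end{equation}
For a matrix of velocity moments, the determinant can only be small if the density is small or concentrated. The next lemma quantifies this. Let $\bar q=3/(3-2s)$, so that $H^s(\R^3)\subset L^{2\bar q}(\R^3)$.

\begin{lemma}\label{l:interpolation}
Let $\varphi\ge0$ be bounded and compactly supported in $\R^3$, let $w\in\R^3$, and let $\mathbb A=\int\varphi\,(1,v-w)\otimes(1,v-w)\d v$. Then
\[ \int\varphi^q\d v\le C(\det\mathbb A)^{\alpha/3}\,\|\varphi\|_{L^{\bar q}}^{1-\alpha}. \]
\end{lemma}

\begin{proof}
We may assume that $m=\int\varphi>0$. Let $\Gamma$ be the covariance matrix of $\varphi/m$, so that $\det\mathbb A=m^4\det\Gamma$. By Chebyshev's inequality, half of the mass lies in an ellipsoid of volume $C(\det\Gamma)^{1/2}$. H\"older's inequality then gives $m\le C\|\varphi\|_{L^{\bar q}}(\det\Gamma)^{s/3}$, that is,
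\[ m^{\frac43+\frac1s}\le C(\det\mathbb A)^{1/3}\|\varphi\|_{L^{\bar q}}^{1/s}. \]
On the other hand, interpolation between $L^1$ and $L^{\bar q}$ gives
\[ \int\varphi^q\d v\le m^{q-\frac\alpha{2s}}\|\varphi\|_{L^{\bar q}}^{\frac\alpha{2s}}. \]
The lemma follows, since $q-\frac\alpha{2s}=\alpha(\frac43+\frac1s)$ and $\frac{3\alpha}{2s}=1-\alpha$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:gain}]
Let $\chi_i=\chi_0(\cdot-i)\ge0$, $i\in\mathbb Z^3$, be a smooth partition of unity with $\chi_0$ supported in $B_1$. Put $\varphi_i=\chi_i\phi h$, and define in the frame moving with velocity $i$
\[ \mathbb A_i(t,y)=\one_{t<0}\int\varphi_i(t,y+ti,v)\,(1,v-i)\otimes(1,v-i)\d v. \]
For $t<0$, the divergence of $\mathbb A_i$ is $\int\chi_i\,(1,v-i)\,\cT(\phi h)\d v$, evaluated at $x=y+ti$. There is also a part on $\{t=0\}$, whose mass is at most
\[ C\iint\varphi_i(0,x,v)\d v\d x=C\int_{D_{\rho_2}}\int\chi_i\cT(\phi h)\d v\d x\d t. \]
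The components of the functions $\chi_i\,(1,v-i)$ form an admissible family. Thus Lemma \ref{l:balance} gives $\sum_i\|\operatorname{Div}\mathbb A_i\|_{\mathcal M}\lesssim U$, and by \eqref{e:serre},
\begin{equation}\label{e:det}
\sum_i\int_{\R^4}(\det\mathbb A_i)^{1/3}\lesssim U^{4/3}.
\end{equation}
By \eqref{e:utilde} and the Sobolev inequality on each unit ball,
\[ \sum_i\|\varphi_i\|_{L^{\bar q}}\lesssim\sum_i\|\tilde u\|^2_{L^{2\bar q}(B_1(i))}\le C\|\tilde u\|_{H^s}^2\lesssim[u_{\rho_2}]^2_{B_{\rho_2L}}. \]
The integral of the right-hand side over $D_{\rho_2}$ is $\cE(\rho_2)/\kappa$.

Finally, $f\lesssim h$ on $\{f>k_{\rho_1}\}$, so that $Y(\rho_1)\lesssim\sum_i\iiint\varphi_i^q$. We apply Lemma \ref{l:interpolation} to each $\varphi_i(t,x,\cdot)$. H\"older's inequality in $(i,t,x)$, together with \eqref{e:det} and the last bound, finishes the proof.
\end{proof}

\section{Proofs of the main results}\label{s:theorems}

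Theorem \ref{thm:criterion} follows by iterating Propositions \ref{p:entropy} and \ref{p:gain}. Theorem \ref{thm:partial} is then a consequence of Corollary \ref{c:global}.

\subsection{Proof of Theorem \ref{thm:criterion}}

\begin{proof}
We work with the rescaled solution of Section \ref{ss:rescaling}. Let $\mathcal D=\kappa^{9/(2s)}r^{\beta-\beta_0}$, and normalize
\[ \mathsf E=\cE/\mathcal D,\qquad\mathsf Y=Y/\mathcal D,\qquad\mathsf Z=\mathsf E+\mathsf Y. \]
By \eqref{e:smallness2}, $\mathsf E\le1$ on $[1,2]$. We have
\[ U/\mathcal D\le2\,\mathsf Z(\rho_2)^\vartheta\,\mathsf Y(\rho_2)^{1-\vartheta}\le2\,\mathsf Z(\rho_2), \]
and so Proposition \ref{p:entropy} gives
\begin{equation}\label{e:iter1}
\mathsf Z(\rho_1)\le C|\log r|^N\eps^{-N}\,\mathsf Z(\rho_2)^\vartheta\,\mathsf Y(\rho_2)^{1-\vartheta}.
\end{equation}
Since $1-\alpha=\frac{3\alpha}{2s}$, we have $\kappa^{\alpha-1}\mathcal D^{\alpha/3}=r^{2\epsilon_1}$ with $\epsilon_1=\alpha(\beta-\beta_0)/6>0$. For small $r$, one factor $r^{\epsilon_1}$ absorbs the constant and the logarithms in Proposition \ref{p:gain}. Hence
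\begin{equation}\label{e:iter2}
\mathsf Y(\rho_1)\le r^{\epsilon_1}\eps^{-N}\,\mathsf E(\rho_2)^{1-\alpha}\,\mathsf Z(\rho_2)^{4\alpha/3}.
\end{equation}
Both inequalities hold for all $1\le\rho_1<\rho_2\le2$, with $\eps=\rho_2-\rho_1$.

We first bound $\mathsf Z(3/2)$. Since $\mathsf E\le1$ and $4\alpha/3<1$, \eqref{e:iter2} and Young's inequality give
\[ \mathsf Z(\rho_1)\le\tfrac12\mathsf Z(\rho_2)+C(\rho_2-\rho_1)^{-N'} \]
for some $N'$. The function $\mathsf Z$ is bounded on $[1,2]$. The standard absorption lemma \cite[Lemma 6.1]{Giusti} therefore yields $\mathsf Z(3/2)\le C_0$, with $C_0$ independent of $r$.

Now let $\mathsf Z_j=\mathsf Z(1+2^{-j-1})$ for $j\ge0$. We split each interval between consecutive radii at its midpoint. We use \eqref{e:iter2}, with $\mathsf E\le\mathsf Z$, on the outer half, and \eqref{e:iter1} on the inner half. The result is
\[ \mathsf Z_{j+1}\le C|\log r|^Nr^{\epsilon_1(1-\vartheta)}\;4^{Nj}\;\mathsf Z_j^{\,1+\alpha(1-\vartheta)/3},\qquad\mathsf Z_0\le C_0 . \]
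The exponent of $\mathsf Z_j$ is larger than one, and the leading factor tends to zero with $r$. For $r<r_0$, it follows that $\mathsf Z_j\to0$ (see \cite[Lemma 7.1]{Giusti}). Thus $Y(1)=0$, which means that the rescaled solution is at most $2$ in $D_1\times B_L$. In the original variables, $f\le2r^{-3}$ in $\cC_{r,1}(P_0)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:partial}}

\begin{proof}
Note that $\frac{15s}{6-s}<3$, so Theorem \ref{thm:criterion} applies. Choose $R_0$ such that $|v|\le R_0-1$ on $K$, and let $f_n$ be as in Definition \ref{d:solution}. By Corollary \ref{c:global}, the measures
\[ \mu_n=\one_{|v|<R_0}\Big(\int_{B_{R_0}}\frac{|\sqrt{f_n}(t,x,v)-\sqrt{f_n}(t,x,w)|^2}{|v-w|^{3+2s}}\d w\Big)\d v\d x\d t \]
have mass at most $C(1+T)$. Along a subsequence, they converge weakly to a measure $\mu$ with the same bound.

Let $\beta=\beta_0+\varkappa_0-\varkappa$. Given $P=(t,x,v)\in K$ and a small $r$, we put $P^+=(t+\tau/2,\,x+\tau v/2,\,v)$ and let $\cC(P)$ be the closure of $\cC_{r,2}(P^+)$. Since $r\le R$, the cylinder $\cC_{r,1}(P^+)$ contains the Euclidean ball with center $P$ and radius $c\tau r=cr^{1-\gamma}$, where $c=1/(2+2R_0)$.

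Suppose that $\mu(\cC(P))<r^\beta$. As $\cC(P)$ is compact, $f_n$ satisfies \eqref{e:smallness} at $P^+$ for all large $n$ in the subsequence. Theorem \ref{thm:criterion} gives $f_n\le2r^{-3}$ in that ball, and the bound passes to the weak limit $f$. Hence the set in \eqref{e:quantitative} is contained in $\{P\in K\colon\mu(\cC(P))\ge r^\beta\}$.

For any fixed point, the set of those $P$ for which $\cC(P)$ contains it has measure at most $C\tau^4R^6$. Moreover,
\[ \tau^4R^6=r^{9-4\gamma+\frac{3\gamma}{2s}}=r^{\beta_0+\varkappa_0}. \]
By Chebyshev's inequality and Fubini's theorem,
\[ |\{P\in K\colon\mu(\cC(P))\ge r^\beta\}|\le r^{-\beta}\int_K\mu(\cC(P))\d P\le C(1+T)\,r^{\varkappa}. \]
This proves \eqref{e:quantitative}.

If $K'$ is a compact subset of the interior of $K$ and $r$ is small, then the set in \eqref{e:quantitative} contains the open $cr^{1-\gamma}$-neighborhood of $\Sigma\cap K'$. So $\Sigma\cap K'$ has upper Minkowski dimension at most $7-\varkappa/(1-\gamma)$. We let $\varkappa\to\varkappa_0$ and exhaust the domain by compact sets to obtain the bound on $\dim_H\Sigma$.

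For an inverse power law with $2<p<3$, we have $s\in(1/2,1)$ and $\gamma=1-4s<-2s$. Then
\[ \varkappa_0=\frac{2(1-s)(3-2s)}s>0,\qquad\frac{\varkappa_0}{1-\gamma}=\frac{(1-s)(3-2s)}{2s^2}=\frac{(p-2)(3p-5)}2, \]
which gives the last statement.
\end{proof}

\end{document}
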